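\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Eig}{Eig}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Std}{Std}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
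\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\sems}{\mathrm{ss}}
\newcommand{\LG}{{}^LG}
\newcommand{\LM}{{}^LM}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}

\title[Fargues--Scholze without semisimplification]{The Fargues--Scholze correspondence without semisimplification for special orthogonal and unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a special orthogonal or unitary group over an arbitrary $p$-adic field. The Fargues--Scholze parameter of an irreducible representation $\pi$ of $G$ is known to be the semisimplification of the $L$-parameter given by the endoscopic classification. We remove the semisimplification. Among the eigenvalues of the Hecke eigensheaves on $\Bun_G$ whose stalk at the trivial bundle contains $\pi$ there is a greatest one, and it is the endoscopic parameter of $\pi$, monodromy included. The representation need not be tempered or generic, and for even orthogonal groups there is no outer ambiguity.
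\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\mathbb Q_p$ and let $G$ be a connected reductive group over $K$. Write $\Pi(G)$ for the set of irreducible smooth representations of $G(K)$, and $\Phi(G)$ for the set of $\hat G$-conjugacy classes of $L$-parameters
\[
\phi:W_K\times\SL_2(\mathbb C)\longrightarrow\LG ,
\]
relevant or not. For special orthogonal and unitary groups, the endoscopic classification \cite{Art,Mok,KMSW,CZ,Ish} provides a map $\rec_G:\Pi(G)\to\Phi(G)$, at first only up to the outer automorphism in the even orthogonal case. For arbitrary $G$, Fargues and Scholze \cite{FS} attach to each $\pi\in\Pi(G)$ a semisimple parameter $\rec^\FS_G(\pi)$, by means of the Hecke operators on the stack $\Bun_G$. The two constructions are related by
\begin{equation}\label{ss}
\rec^\FS_G(\pi)=\rec_G(\pi)^\sems .
\end{equation}
Peng \cite{Pen} proved this for odd $p$, unramified $K/\mathbb Q_p$ and $G$ split by an unramified extension, and used it to remove the outer ambiguity from $\rec_G$. Daniels, van Hoften, Kim and Zhang \cite{DHKZ} extended both results to all special orthogonal and unitary groups. From now on $\rec_G$ is the unambiguous map.

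The identity \eqref{ss} does not determine $\rec_G(\pi)$. Excursion operators act through the Bernstein center, so they cannot tell the trivial representation from the Steinberg representation. We show that the missing information is nevertheless contained in the Hecke action.

Fix a prime $\ell\neq p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. A parameter $\phi$ then gives an $\ell$-adic homomorphism $W_K\to\LG$ with monodromy operator $N_\phi$, and one can speak of Hecke eigensheaves on $\Bun_G$ with eigenvalue $\phi$; see \S\ref{s:eigen}. For $\pi\in\Pi(G)$ put
\[
\Eig(\pi)=\left\{\phi\in\Phi(G)\ \middle|\ \begin{array}{l}\pi\text{ is a subquotient of the cohomology of }i_1^*\cF\\ \text{for some Hecke eigensheaf }\cF\text{ with eigenvalue }\phi\end{array}\right\},
\]
where $i_1$ is the inclusion of the stratum of trivial bundles. Every member of $\Eig(\pi)$ has semisimplification $\rec_G^\FS(\pi)$.

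We order parameters by the size of their monodromy. Let $\Std$ be the standard representation of the dual group. For an irreducible Weil representation $\rho$ and $k\geq1$, let $r_{\rho,k}(\phi)$ be the rank of $N_\phi^k$ on the $\rho$-isotypic part of $\Std\circ\phi^\sems$. Write $\phi'\prec\phi$ if the two parameters have the same semisimplification and $r_{\rho,k}(\phi')\leq r_{\rho,k}(\phi)$ for all $\rho$ and $k$, with at least one strict inequality.

\begin{mainthm}\label{A}
Let $p$ be any prime, let $K/\mathbb Q_p$ be any finite extension, and let $G$ be the special orthogonal group of a quadratic space over $K$ or the unitary group of a Hermitian space over a quadratic extension of $K$. For every $\pi\in\Pi(G)$:
\begin{enumerate}
\item the parameter $\rec_G(\pi)$ belongs to $\Eig(\pi)$;
\item every other $\phi\in\Eig(\pi)$ satisfies $\phi\prec\rec_G(\pi)$.
\end{enumerate}
Thus $\pi\mapsto\max\Eig(\pi)$ is a well-defined lift of $\rec_G^\FS$ to $\Phi(G)$, and
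\[
\max\Eig(\pi)=\rec_G(\pi).
\]
\end{mainthm}

\begin{rem*}\leavevmode
\begin{enumerate}
\item Earlier cases of \eqref{ss} and of its analogues for other groups are in \cite{FS,HKW,Ham1,BMHN}; see also \cite{SW}. We use \eqref{ss} as an input, and with it the endoscopic classification, whose status is described in \cite[\S1.3]{DHKZ}. The arguments we add are local.
\item For elliptic representations of $\GL_n$, Dat \cite{Dat} recovered the full parameter from the cohomology complex of the Lubin--Tate tower. Fargues \cite{Far16} conjectured that eigensheaves exist for all discrete parameters. They have been constructed for supercuspidal parameters \cite{AL,BMHN,Pen,SW} and for generic toral parameters \cite{Ham2}, all of which have $N_\phi=0$.
\item A relation between monodromy and supports on the stack of parameters is expected from the categorical form of the local Langlands conjecture \cite{Hel,BCHN,Zhu,FS}. Hansen and Mann \cite{HM} prove cases of that conjecture under a hypothesis on Eisenstein series. We assume neither the conjecture nor the hypothesis.
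\item We do not treat symplectic groups or the labelling of the members of an $L$-packet. For the groups of Theorem~\ref{A} we also do not decide whether every degeneration of $\rec_G(\pi)$ lies in $\Eig(\pi)$. For $\GL_n$ we do.
\end{enumerate}
\end{rem*}

\begin{maincor}\label{B}
Let $G$ be as in Theorem~\ref{A}, or let $G=\GL_n$.
\begin{enumerate}
\item Every $\phi\in\Phi(G)$ is the eigenvalue of a nonzero Hecke eigensheaf on $\Bun_G$.
\item If $\phi$ is bounded, then its $L$-packet is $\{\pi\in\Pi(G):\phi\in\Eig(\pi)\}$.
\item If $G=\GL_n$, then $\Eig(\pi)$ consists exactly of $\rec_G(\pi)$ and all $\phi\prec\rec_G(\pi)$.
\end{enumerate}
\end{maincor}

Theorem~\ref{A} is proved in \S\ref{s:proof} and Corollary~\ref{B} in \S\ref{s:app}.

\subsection{An overview of the proof}

Constant term functors commute with Hecke operators up to a filtration. In \S\ref{s:CT} we deduce that the Jacquet modules of an eigensheaf impose inequalities of Hilbert--Mumford type on the monodromy of its eigenvalue. Applied to the Langlands data of $\pi$, these give Theorem~\ref{A}(2). The same filtration reduces Theorem~\ref{A}(1) to square-integrable representations.

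The main difficulty is to produce monodromy, and this is done in \S\ref{s:chern}. The Chern class of the tautological line bundle on a minuscule Hecke stack fails to commute with a second Hecke operator. The commutator is the class of the diagonal of $\mathrm{Div}^1\times\mathrm{Div}^1$ times the Casimir tensor. Integrating over one leg gives an endomorphism of any eigensheaf with eigenvalue $\phi^\sems$. We use it to show that, for a suitable induced representation, the obstructions to deforming the eigenvalue along $t\mapsto(\phi^\sems,tN_\phi)$ vanish.

For a discrete parameter $\phi$ this gives an eigensheaf containing one member of the packet. As in \cite{Ham1,BMHN,Pen}, the other members are reached with the Lefschetz formula of Hansen, Kaletha and Weinstein \cite{HKW}. To apply it, we show that the category generated by the $\phi$-eigensheaves embeds into the category of sheaves on the semistable locus.

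\subsection{Notation and conventions}

We put $\Lambda=\overline{\mathbb Q}_\ell\cong\mathbb C$ and $W=W_K$, and fix a Frobenius element $\Fr\in W$. Uniformizers correspond to geometric Frobenius elements, so $|\cdot|$ is the character of $\Lambda(1)$. The \emph{exponent} of $\alpha\in\Lambda^\times$ is the real number $a$ with $|\alpha|=|\Fr|^a$. The exponent of an irreducible Weil representation is the real number $a$ for which its twist by $|\cdot|^{-a}$ is bounded. Representations of $\LG$ are algebraic and factor through a finite Galois form.

For a parabolic subgroup $P$ with Levi subgroup $M$, we write $I_P$ and $r_P$ for normalized induction and the normalized Jacquet functor, and $\iota$ for the embedding $\LM\to\LG$. The group $X^*(M)$ of $K$-rational characters is identified with the group of $W$-invariant central cocharacters of $\hat M$. An element of $X^*(M)_{\mathbb R}$ is \emph{strictly dominant} if it is positive on the coroots of the unipotent radical of $P$, and \emph{dominant} if it is nonnegative on them. For $\sigma\in\Pi(M)$, the absolute value of the central character defines $\nu(\sigma)\in X^*(M)_{\mathbb R}$.

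An irreducible representation \emph{occurs in} a complex if it is a subquotient of its cohomology. A complex has \emph{finite length} if its total cohomology does. It is \emph{locally finite} if its cohomology is a union of representations of finite length.

\section{The endoscopic correspondence}

\subsection{The groups}

Let $K_1/K$ be an extension of degree at most two. From now on $G$ is one of the following.
\begin{itemize}
\item[\textbf{O}] $K_1=K$, and $G$ is the special orthogonal group of a quadratic space.
\item[\textbf{U}] $K_1\neq K$, and $G$ is the unitary group of a Hermitian space over $K_1$.
\item[\textbf{GL}] $G=\Res_{K_1/K}\GL_d$.
\end{itemize}
The split group $\SO_2$ is counted in Case GL, so the center is compact in Cases O and U. Every Levi subgroup of $G$ is a product of such groups.

The standard representation $\Std$ is a representation of $\hat G\rtimes W_{K_1}$. Let $V$ be the representation of $\LG$ induced from $\Std\oplus\Std^\vee$. It embeds $\hat G$ in $\SL(V)$, and its restriction to $\hat G$ is a sum of minuscule representations. Put $(a,b)=\tr(ab\mid V)$ for $a,b\in\hg$. We identify cocharacters with their derivatives. The form is positive definite on the real span of the cocharacters of any torus in $\hat G$.

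\subsection{The $L$-parameters}\label{s:param}

For a parameter $\phi$, let $h=h_\phi$ be its restriction to the diagonal torus of $\SL_2$, and let $N=N_\phi$ be the image of the upper triangular nilpotent generator. Then $\lambda=\phi^\sems$ is given by $\lambda(w)=\phi(w)h(|w|^{1/2})$, and $\mathrm{Ad}(\lambda(w))N=|w|N$. By Malcev's theorem on $\mathfrak{sl}_2$-triples, applied in the centralizer of $\phi(W)$, the pair $(\lambda,h)$ determines $\phi$ up to conjugacy.

Let $H=Z_{\hat G}(\lambda)$, a reductive group. The $\hat G$-component of a suitable power of $\lambda(\Fr)$ is central in $H$. Hence there is a unique element $x=x_\lambda$, in the real span of the cocharacters of the center of $H$, which acts on each eigenspace of $\lambda(\Fr)$ in each representation of $\LG$ by the exponent of the eigenvalue. The element $\nu_\phi=x-h/2$ commutes with $\phi(\SL_2)$, so
\[
x=\nu_\phi+h/2,\qquad(\nu_\phi,h)=0 .
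\]
The parameter $\phi$ is bounded if and only if $\nu_\phi=0$. In particular, a bounded parameter is determined by its semisimplification.

\subsection{The correspondence}

The following theorem collects results of \cite{Art,Mok,KMSW,CZ,Ish}, \cite[Theorem 7.1.1]{Pen} and \cite[\S1.3]{DHKZ}, and of \cite[Theorem 6.6.1]{HKW} in Case GL. Parts (1) and (3) also hold for the inner forms of the groups in Case GL.

\begin{thm}\label{known}\leavevmode
\begin{enumerate}
\item The map $\rec_G$ has finite fibers. A representation is tempered, or essentially square-integrable, exactly when its parameter is bounded, or discrete. If $G$ is quasisplit, the fiber over a discrete parameter is nonempty, and in Case GL it is a singleton.
\item For every $\pi\in\Pi(G)$ there are a parabolic subgroup $P$ and an essentially square-integrable $\sigma\in\Pi(M)$ such that $\pi\hookrightarrow I_P\sigma$, the element $-\nu(\sigma)$ is dominant, and $\rec_G(\pi)=\iota\circ\rec_M(\sigma)$.
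\item For every $\pi$ one has $\rec_G^\FS(\pi)=\rec_G(\pi)^\sems$.
\end{enumerate}
\end{thm}

In (2) one has $\nu_{\rec_G(\pi)}=\nu(\sigma)$. If $\sigma$ is any irreducible representation of an inner form of $M$ and $\lambda=\iota\circ\rec^\FS(\sigma)$, then compatibility with central characters \cite[Theorem I.9.6]{FS} gives
\begin{equation}\label{central}
(x_\lambda,y)=(\nu(\sigma),y)\qquad\text{for all }y\in X^*(M).
\end{equation}

We also need two homological facts. If $\pi,\pi'$ are square-integrable with unitary central characters, then by \cite{OS}
\begin{equation}\label{ext}
\RHom(\pi,\pi')=\begin{cases}0&\text{if }\pi\not\cong\pi',\\ \Lambda&\text{if }\pi\cong\pi',\text{ in Cases O and U},\\ \Lambda\oplus\Lambda[-1]&\text{if }\pi\cong\pi',\text{ in Case GL and for its inner forms}.\end{cases}
\end{equation}
The Euler--Poincar\'e pairing of representations of finite length is the elliptic pairing of their characters when the center is compact, and it is zero when the center is not compact \cite[III.4]{SS}.

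\section{Hecke eigensheaves on $\Bun_G$}

\subsection{Hecke operators}

We use the six-functor formalism $D(-)$ with coefficients in $\Lambda$ that is obtained from motivic sheaves by $\ell$-adic base change; see \cite{Sch}, \cite[Notation]{HHS} and \cite{TL}. It satisfies excision, and $\cD=D(\Bun_G)$ is the category $D_{\mathrm{lis}}(\Bun_G,\Lambda)$ of \cite{FS}. For $b\in B(G)$, sheaves on the stratum $i_b:\Bun_G^b\to\Bun_G$ are complexes of smooth representations of $G_b(K)$. If $b$ is basic, then $\Bun_{G_b}\cong\Bun_G$, compatibly with Hecke operators.

The diamond $X=\mathrm{Div}^1$ is proper and cohomologically smooth of dimension one. Representations of $W$ define local systems on $X$, whose cohomology is the cohomology of $W$. Over $X$, the symbol $\Lambda(1)$ means the Tate twist of the universal divisor, that is, the character $|\cdot|$.

For a finite set $I$ and $U\in\Rep(\LG^I)$, the Satake sheaf $\cS_U$ on the local Hecke stack is universally locally acyclic (ULA) over $X^I$. It is the kernel of a functor $T_U:\cD\to D(\Bun_G\times X^I)$, whose values are objects of $\cD$ with an action of $W^I$. After forgetting the action, $T_U$ depends only on the restriction of $U$ to the diagonal $\hat G$. It preserves compact objects and ULA objects, and $T_{U^\vee}$ is its adjoint on both sides \cite[IX.2]{FS}. An object is both compact and ULA exactly when it has finitely many nonzero stalks, all of finite length.

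\subsection{The spectral action and eigensheaves}\label{s:eigen}

Let $\Par_G=Z^1(W,\hat G)/\hat G$. The scheme $Z^1(W,\hat G)$ is a disjoint union of affine schemes of finite type, and it is isomorphic to the scheme of Weil--Deligne pairs $(r,N)$ \cite[VIII.1, VIII.2]{FS}. We regard a parameter $\phi$ as the point $(\phi^\sems,N_\phi)$. A representation $U$ of $\hat G$ defines a vector bundle on $\Par_G$, denoted by the calligraphic letter $\cU$. By \cite[Corollary X.1.3]{FS}, the category $\QCoh(\Par_G)$ acts on $\cD$, and $\cU*B=T_UB$ compatibly with the actions of the groups $W^I$.

A \emph{covariant} is a morphism $f:\cU\to\cU'$ of the form
\begin{equation}\label{cov}
f=\beta\circ\gamma\circ\alpha ,
\end{equation}
where $\gamma\in W^I$ acts on the bundle attached to some $U''\in\Rep(\LG^I)$, and $\alpha:U\to U''$ and $\beta:U''\to U'$ are $\hat G$-equivariant. On a connected component $Z$ of $Z^1(W,\hat G)$, every equivariant regular map $Z\to\Hom(U,U')$ is given by a covariant. To see this, embed $Z$ in some $\hat G^n$, extend the map using linear reductivity, and apply the Peter--Weyl theorem to $\hat G^{n+1}$. This is V.~Lafforgue's argument for excursion operators \cite[\S10]{Laf}.

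Let $\cR_\phi\in\QCoh(\Par_G)$ be the direct image of $\Lambda$ along $\phi:\operatorname{Spec}\Lambda\to\Par_G$. It is a commutative algebra. A \emph{Hecke eigensheaf with eigenvalue $\phi$}, or \emph{$\phi$-eigensheaf}, is an $\cR_\phi$-module $\cF$ in $\cD$. We impose no finiteness condition. For such $\cF$ there are isomorphisms
\begin{equation}\label{eigen}
\cE*\cF\cong\cE_\phi\otimes\cF\qquad(\cE\in\QCoh(\Par_G)),
\end{equation}
natural and monoidal in $\cE$, where $\cE_\phi$ is the derived fiber. In particular $T_U\cF\cong\cF\boxtimes U_\phi$ on $\Bun_G\times X^I$, compatibly with fusion. The object $\cR_\phi*B$ is the free $\cR_\phi$-module on $B$. Hence the following are equivalent for $B\in\cD$: the object $\cR_\phi*B$ is nonzero; the unit $B\to\cR_\phi*B$ is nonzero; $\RHom(B,\cF)\neq0$ for some $\phi$-eigensheaf $\cF$.

A \emph{weak $\phi$-eigensheaf} is an object $\cF$ with isomorphisms $\cU*\cF\cong U\otimes\cF$ for $U\in\Rep(\hat G)$, under which every covariant $f$ acts as $f(\phi)\otimes1$. This auxiliary notion involves only Hecke operators and their Weil actions. It is therefore compatible with external products and with twisting by characters \cite[IX.6]{FS}.

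For a semisimple parameter $\lambda$, let $\mathfrak m_\lambda\subset\cO(\Par_G)$ be its maximal ideal. An object $B\in\cD$ is \emph{$\lambda$-torsion} if $B[1/f]=0$ for all $f\in\mathfrak m_\lambda$. Every $\phi$-eigensheaf is $\phi^\sems$-torsion. By Theorem~\ref{known} and \cite[Theorem IX.7.2]{FS}, the ideal $\mathfrak m_\lambda$ cuts out finitely many points of the Bernstein variety of each $G_b$. So $i_b^*B$ and $i_b^!B$ are locally finite when $B$ is $\lambda$-torsion.

\begin{lm}\label{Q}
Let $\pi$ be an irreducible representation of a reductive $p$-adic group. There is a complex $Q_\pi$ of finite length, killed by a power of the annihilator of $\pi$ in the Bernstein center, with the following property. If $B$ is locally finite, then $\RHom(Q_\pi,B)\neq0$ if and only if $\pi$ occurs in $B$.
\end{lm}
\begin{proof}
Let $\cP$ be a finitely generated projective generator of the Bernstein block of $\pi$. Let $\mathfrak Z$ be the center of the block, $\mathfrak n\subset\mathfrak Z$ the annihilator of $\pi$, and $\hat{\mathfrak Z}$ the completion at $\mathfrak n$. The algebra $\End(\cP)\otimes_{\mathfrak Z}\hat{\mathfrak Z}$ is finite over $\hat{\mathfrak Z}$, so it has a primitive idempotent $\epsilon$ attached to $\pi$. Let $\mathrm{Kos}$ be the Koszul complex on generators of $\mathfrak n$, and let $Q_\pi$ be the summand cut out by $\epsilon$ in $\cP\otimes\hat{\mathfrak Z}\otimes\mathrm{Kos}\simeq\cP\otimes\mathrm{Kos}$. Then $\RHom(Q_\pi,B)$ is the dual Koszul complex of $\Hom(\cP,B)_{\mathfrak n}\epsilon$. The cohomology of the latter complex is $\mathfrak n$-power torsion, and it is nonzero exactly when $\pi$ occurs in $B$. The Koszul complex of a nonzero torsion complex is nonzero.
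\end{proof}

\subsection{The weak Kottwitz conjecture}

Suppose $G$ is quasisplit in Case O or U, and let $\phi$ be discrete. Let $\Pi_\phi$ be the disjoint union of the packets of $\phi$ for the groups $G_b$ with $b$ basic. It is in bijection, written $\pi\mapsto\eta_\pi$, with the characters of the elementary abelian $2$-group $S_\phi=Z_{\hat G}(\phi)$. For members $\pi$ and $\pi'$ that live on the strata $b$ and $b'$, one has
\begin{equation}\label{HKW}
\chi\bigl(\RHom(i_{b'}^*T_Vi_{b!}\pi,\pi')\bigr)=\dim\Hom_{S_\phi}(\eta_\pi\eta_{\pi'},V),
\end{equation}
where $\chi$ is the Euler characteristic. Indeed, by adjunction the left side is the elliptic pairing of $\pi$ with $i_b^*T_{V^\vee}i_{b'*}\pi'$, and the elliptic character of this complex is computed in \cite[Theorem 1.0.2]{HKW}. For even orthogonal groups the formula is proved modulo the outer automorphism in \cite[\S3.4]{Pen}. The ambiguity is removed in \cite[\S7.1]{Pen} by an argument that uses only \eqref{ss}, and so applies to all $K$.

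\section{Constant terms of eigensheaves}\label{s:CT}

\subsection{Constant terms and Hecke operators}

Let $P\subset G$ be a parabolic subgroup with Levi subgroup $M$. Let $\CT_P:\cD\to D(\Bun_M)$ be the normalized constant term functor, denoted $\CT_{P!}$ in \cite{HHS}. It commutes with colimits and is transitive. We use the following facts; see \cite[\S2]{HHS}, in particular Corollary 2.2.5, and \cite[Theorem 1.2.1(3)]{HHS}.
\begin{itemize}
\item[(C1)] If $b\in B(M)$ has basic image in $B(G)$, then $i_b^*\CT_P\cong r_{P_b}i_b^*$. If $G$ is quasisplit, all Jacquet functors on basic strata arise in this way.
\item[(C2)] Suppose $G$ is quasisplit and $b\in B(G)$ is not basic. Then $b$ comes from a basic element of a proper Levi subgroup $M$, with $M_b=G_b$. There are opposite parabolic subgroups $P,\bar P$ with Levi subgroup $M$, and a character $\omega$, such that up to shifts $i_b^*\CT_P\cong\omega\otimes i_b^*$ and $i_b^*\CT_{\bar P}\cong\omega\otimes i_b^!$.
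\end{itemize}

Fix a strictly dominant $y\in X^*(M)$. The \emph{degree} of an $M$-bundle or a $P$-bundle is the degree of the line bundle defined by $y$. A $P$-reduction of the trivial $G$-bundle is a map from the curve to $G/P$, where $y$ defines an anti-ample line bundle. So its degree is at most $0$, with equality only if the map is constant with value in $(G/P)(K)$. This gives:
\begin{itemize}
\item[(C3)] For a complex $Q$ of $G(K)$-representations, $\CT_P(i_{1!}Q)$ vanishes on the components of positive degree, and its part of degree $0$ is $i_{1!}r_PQ$.
\end{itemize}

For $U\in\Rep(\hat G)$, let $U_k\in\Rep(\hat M)$ be the subspace of $y$-weight $k$. The next proposition follows a standard pattern; see \cite{BG}, and \cite[Theorem 6.1]{Ham2} for Eisenstein series from a Borel subgroup. The general compatibility is announced in \cite[\S1.4]{HHS}.

\begin{prop}\label{fil}
The functor $\cU_k*-$ raises degrees by $k$. For $B\in\cD$, the object $\CT_P(\cU*B)$ has a finite decreasing filtration $F^\bullet$, natural in $B$, with
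\[
\mathrm{gr}^k\CT_P(\cU*B)\cong\cU_k*\CT_P(B).
\]
The map induced by a covariant $f:\cU\to\cU'$ lifts to a filtered map, which acts on the graded pieces by the restriction of $f$ to $\Par_M$.
\end{prop}
\begin{proof}
First let $U\in\Rep(\LG^I)$. Consider the stack of pairs consisting of a $P$-bundle $\cE_P$ and a modification $\cE'$ of the induced $G$-bundle at legs indexed by $I$. Pull $B$ back to it by way of $\cE'$. By base change, $\CT_P(T_UB)$ is the $!$-pushforward of $B\otimes\cS_U$ to $\Bun_M\times X^I$, tensored with the normalizing factor.

At each geometric point, $\cE'$ inherits a reduction $\cE'_P$. Put $k=\deg\cE_P-\deg\cE'_P$. By the closure relations for semi-infinite orbits \cite[VI.3]{FS}, the loci $\{k\geq k_0\}$ are open, and the locus where $k$ is constant is open and closed in the Hecke stack of $P$. Excision gives the filtration.

To compute a graded piece, first push forward along the map that remembers only $\cE'_P$ and the induced modification of $M$-bundles. This replaces $\cS_U$ by its constant term. That is the Satake sheaf of $U|_{\LM^I}$, up to a shift and a cyclotomic twist by the half-sum of the roots of the unipotent radical \cite[VI.7, VI.9, IX.7.1]{FS}. The normalizing factor, which is a shift of $\delta_P^{1/2}$, cancels both. So the $k$-th graded piece is $T_{U_{\pm k}}\CT_P(B)$, and this Hecke operator raises degrees by $k$.

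The sign depends only on conventions, and we read it off for $\GL_2$. Let $U$ be standard, let $y$ be the first diagonal entry, and let $B$ be the constant sheaf. Over the trivial bundle the open stratum is $\mathbb A^1\subset\mathbb P^1$, and it contributes $H^2_c(\mathbb A^1,\Lambda)(\frac12)=|\cdot|^{-1/2}$. Since $r_P(\mathbf 1)=|\cdot|^{-1/2}\boxtimes|\cdot|^{1/2}$, the open stratum corresponds to the larger $y$-weight. So the sign is $+$.

The filtration is defined over $X^I$, is functorial in $\cS_U$, and commutes with base change on $X^I$. Thus it is $W^I$-equivariant and compatible with fusion. After replacing $X$ by a finite \'etale cover, it is defined and functorial for $U\in\Rep(\hat G)$. The last assertion now follows from \eqref{cov}.
\end{proof}

\subsection{A numerical criterion}\label{s:HM}

Let $\cF$ be a $\phi$-eigensheaf, let $b\in B(M)$ be basic, and suppose that $\sigma$ occurs in $i_b^*\CT_P\cF$. Proposition~\ref{fil} for trivial $U$ and $U'$ shows that $\iota\circ\rec^\FS(\sigma)$ is conjugate to $\lambda=\phi^\sems$. Conjugate $\phi$ so that they are equal. Then $X^*(M)$ consists of cocharacters of $H=Z_{\hat G}(\lambda)$.

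\begin{lm}\label{HM}
Let $f:\hg\to U$ be a $\hat G$-equivariant polynomial map, and let $e\in\End_H(U)$ be a projector with $ef(N_\phi)\neq0$. Then every strictly dominant $y\in X^*(M)$ has a nonnegative weight on $eU$.
\end{lm}
\begin{proof}
Let $Z$ be the component containing $\lambda$. The orbit of $\lambda$ is closed, so there is an equivariant map $e_0:Z\to\End(U)$ with $e_0(\lambda,0)=e$. Let $\tilde e:\cU\to\cU$ and $\tilde f:\cO\to\cU$ be covariants given on $Z$ by $(r,N)\mapsto e_0(r,0)$ and $(r,N)\mapsto f(N)$. Put
\[
q(T)=\prod_{k\geq0}\det(T-\tilde e\mid\cU_k)\in\cO(\Par_M)[T].
\]
By the Cayley--Hamilton theorem, the $k$-th factor of $q(\tilde e)$ kills $\mathrm{gr}^k$. So $q(\tilde e)$ kills $F^0\CT_P(\cU*\cF)$. The map $\CT_P\cF\to\CT_P(\cU*\cF)$ induced by $\tilde f$ factors through $F^0$. Hence $\tilde e\,q(\tilde e)\tilde f$ induces the zero map. Under \eqref{eigen} this map is $ef(N_\phi)\otimes q(1)$. Therefore $q(1)$ kills $\CT_P\cF$, and so it vanishes at $\rec^\FS(\sigma)$. If $e$ were zero on $U_k$ for all $k\geq0$, its value there would be $1$.
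\end{proof}

The next statement is modelled on the description of moment polytopes by covariants in Mumford's appendix to \cite{Nes}.

\begin{cor}\label{KN}
Let $T_H$ be a maximal torus of $H$ containing the cocharacters in $X^*(M)$. For every dominant $y\in X^*(M)_{\mathbb R}$ there is an $H$-conjugate $h'\in X_*(T_H)$ of $h_\phi$ with $(h',y)\geq0$.
\end{cor}
\begin{proof}
There are finitely many such conjugates. So we may assume that $y$ is integral and strictly dominant. Let $h=h_\phi$ and $m=(h,h)$. The linear form $(h,\cdot)$ is a character of the centralizer of $h$. Let $E$ be the irreducible representation of $\hat G$ with this extremal weight. The cocharacters $h$ and $-h$ are conjugate. So by the Cauchy--Schwarz inequality the extreme $h$-weights of $E$ are $\pm m$, and they occur on lines of weights $\pm(h,\cdot)$.

By $\mathfrak{sl}_2$-theory, $v=N_\phi^m$ is a nonzero element of $U=\End(E)$. It spans the top $h$-weight space of $U$, which is stable under the parabolic subgroup defined by $h$. Hence $v$ generates an irreducible $H^\circ$-module with extremal weight $2(h,\cdot)$. The largest $y$-weight on the $H$-module generated by $v$ is therefore $2(h',y)$ for some conjugate $h'$. Apply Lemma~\ref{HM} to $f(N)=N^m$ and to a projector onto this module.
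\end{proof}

\subsection{Compatibility with parabolic induction}

\begin{prop}\label{ind}
Let $\cG$ be a weak $\phi_M$-eigensheaf on $\Bun_M$ such that $i_1^*\cG$ has finite length. If $\pi$ occurs in $I_P(i_1^*\cG)$, then $\phi=\iota\circ\phi_M$ belongs to $\Eig(\pi)$.
\end{prop}
\begin{proof}
Put $A=i_{1!}Q_\pi$. It is compact and $\phi^\sems$-torsion. By Lemma~\ref{Q} it suffices to show that $\cR_\phi*A\neq0$. Put $C=i_{1!}r_PQ_\pi$. The complex
\[
E=\RHom(C,\cG)=\RHom(Q_\pi,I_Pi_1^*\cG)
\]
is bounded and nonzero.

Let $Z$ be the component containing $\phi$, and let $O\subset Z$ be the orbit of $\phi$. Choose a covariant $f:\cO\to\cU$ whose zero locus in $Z$ is the closure of $O$, and put
\[
B=\bigl[\cO\to\cU\to\textstyle\bigwedge^2\cU\to\cdots\bigr]*A ,
\]
with differential $f\wedge-$. Fix a strictly dominant $y$, and let $m$ be the largest $y$-weight on $\bigwedge^\bullet U$. By Proposition~\ref{fil} and (C3), $\CT_PB$ vanishes in degrees greater than $m$. Its part $C'$ of degree $m$ is an iterated extension of the objects $(\bigwedge^j\cU)_m*C[-j]$.

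We claim that $\RHom(C',\cG)\neq0$. It is computed by a spectral sequence with
\[
E_1^{-j,i}=\bigl(\textstyle\bigwedge^jU\bigr)_m^\vee\otimes H^i(E).
\]
The differential $d_1$ is induced by $f(\phi)=0$. Take the nonzero term with $j$ maximal and $i$ minimal. No later differential enters or leaves it, which proves the claim.

Now suppose that $\cR_\phi*A=0$, so that $\cR_\phi*B=0$. Let $s:Z\to\Par_G$ be the projection. The complex $\RHom(B,s_*\cO_Z*B)$ is a $\hat G$-equivariant complex of $\cO(Z)$-modules. It is supported on the closure of $O$, and its derived fiber at $\phi$ is zero. By equivariance its derived restriction to $O$ is zero, so it vanishes in a neighborhood of $O$. In particular the unit $B\to s_*\cO_Z*B$ is killed by a function on $Z$ that does not vanish at $\phi$. Over $Z/\hat G$, the sheaf $s_*\cO_Z$ is a direct sum of bundles attached to representations of $\hat G$. So this function gives a covariant $g:\cO\to\cU'$ with $g(\phi)\neq0$ and $g*B=0$.

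In degree $m$ the graded pieces $\mathrm{gr}^k\CT_P(\cU'*B)$ with $k<0$ vanish, so there the whole object maps to $\mathrm{gr}^0$. It follows that the restriction of $g$ to $\Par_M$ induces the zero map $C'\to\cU'_0*C'$. After applying $\RHom(-,\cG)$, this map becomes contraction with the nonzero vector $g(\phi)\in U'_0$, which is surjective on cohomology. This contradicts the claim.
\end{proof}

\section{Chern classes and monodromy}\label{s:chern}

\subsection{A commutation relation}

Let $\Delta:X\to X^2$ be the diagonal, and let $D_1,D_2$ be the two universal divisors. Over $X^2$, the twist $(1)$ refers to $D_1$. The line bundle $\cO(D_2)|_{D_1}$ is trivialized away from the diagonal, so it has a Chern class with supports
\[
\delta:\Delta_*\Lambda\longrightarrow\Lambda(1)[2].
\]
Let $[\Delta]\in H^2(X^2,\Lambda(1))$ be its image. On a geometric fiber of the second projection, $[\Delta]$ is the Chern class of $\cO(1)$ on the Fargues--Fontaine curve. This class generates $H^2(W,\Lambda(1))$ \cite[\S3]{Far20}. Let $\int:R\Gamma(X,\Lambda(1))[2]\to\Lambda$ be the map that sends it to $1$.

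Since $X$ is smooth, $\Delta^!\Lambda$ is a local system of rank one placed in degree $2$. So the nonzero class $\delta$ identifies $\Delta^!\Lambda(1)[2]$ with $\Lambda$. Consequently $\Delta^!\cS(1)[2]\cong\Delta^*\cS$ for every sheaf $\cS$ that is ULA over $X^2$. For a sheaf $\cS$ on a stack over $X^2$ and an endomorphism $\Omega$ of $\Delta^*\cS$, write $\Delta_*\Omega$ for the composite
\[
\cS\longrightarrow\cS\otimes\Delta_*\Lambda\xrightarrow{\ \Omega\ }\cS\otimes\Delta_*\Lambda\xrightarrow{\ \delta\ }\cS(1)[2].
\]

The sheaf $\cS_{V\boxtimes V}$ is the convolution, in either order, of two copies of $\cS_V$. A morphism $c:\cS_V\to\cS_V(1)[2]$, applied at the first leg, therefore gives two morphisms
\[
c',c'':\cS_{V\boxtimes V}\longrightarrow\cS_{V\boxtimes V}(1)[2].
\]
Writing $c_B:T_VB\to T_VB(1)[2]$ for the induced natural transformation, we label them so that $c'$ induces $T_V(c_B)$ and $c''$ induces $c_{T_VB}$. The following relation is a relative of the deformation of the derived Satake category by loop rotation \cite{BF}, and of the commutator relations over function fields in \cite{LW}.

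\begin{prop}\label{comm}
There are $c:\cS_V\to\cS_V(1)[2]$ and $\Omega\in\End_{\LG}(V\otimes V)$ such that
\[
c'-c''=\Delta_*\Omega\qquad\text{and}\qquad\tr_1\bigl((a\otimes1)\Omega\bigr)=a\quad\text{for all }a\in\hg ,
\]
where $\tr_1$ is the trace over the first factor.
\end{prop}
\begin{proof}
Let $\varrho$ be the defining representation of $G$, regarded as a representation over $K$. For cocharacters $\mu_1,\mu_2$ of a maximal torus $T$, put $\langle\mu_1,\mu_2\rangle_\varrho=\sum_\alpha\langle\alpha,\mu_1\rangle\langle\alpha,\mu_2\rangle$, where $\alpha$ runs over the weights of $\varrho$.

The sheaf $\cS_V$ is supported on minuscule Schubert cells. Over such a cell, the modification $\cE_0\dashrightarrow\cE_1$ at a divisor $D$ has constant type. It therefore induces a filtration by subbundles on $\varrho(\cE_0)|_D$. Put $\cL=\bigotimes_i\det(\mathrm{gr}^i)^{\otimes i}$, and let $c$ be the cup product with $c_1(\cL)$.

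Away from the diagonal, both convolution spaces are the product of two Hecke stacks, and both $c'$ and $c''$ are the cup product with $c_1(\cL)$ on the first factor. This identification lifts $c'-c''$ to a map into $\Delta_*\Delta^!\cS_{V\boxtimes V}(1)[2]=\Delta_*\cS_{V\otimes V}$. Hence $c'-c''=\Delta_*\Omega$ for an element $\Omega$ of $\End(\cS_{V\otimes V})=\End_{\LG}(V\otimes V)$.

The construction of $\Omega$ is \'etale local near the diagonal. To compute it we may therefore replace $K$ by a finite extension and assume that $G$ is split. Let $V_1,V_2$ be members of a fixed decomposition of $V$ into irreducible representations. Then $\Omega$ preserves $V_1\otimes V_2$.

For $\kappa\in X_*(T)$, consider the functor that restricts a sheaf to the semi-infinite orbit of total degree $\kappa$ in the Beilinson--Drinfeld Grassmannian and takes the $!$-pushforward to $X^2$. It sends $\cS_{V_1\boxtimes V_2}$ to a shifted local system with fiber $(V_1\otimes V_2)_\kappa$. Taking traces on this local system gives
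\[
\tr(c')-\tr(c'')=\tr\bigl(\Omega\mid(V_1\otimes V_2)_\kappa\bigr)\cdot[\Delta]\quad\text{in }H^2(X^2,\Lambda(1)).
\]
In either convolution space, the preimage of the orbit is stratified by the types $(\mu_1,\mu_2)$ of the two induced modifications of $T$-bundles. Here $\mu_i$ is a weight of $V_i$ and $\mu_1+\mu_2=\kappa$. Each stratum is an iterated affine space bundle over $X^2$ and contributes a local system of rank one. On the stratum, $\cL$ is obtained by applying the character $\pm\langle\mu_1,\cdot\rangle_\varrho$ to the $T$-bundle that is about to be modified at $D_1$, and restricting to $D_1$. If the modification at $D_1$ comes first, this $T$-bundle is trivial. If it comes second, then $\cL$ is the power of $\cO(D_2)|_{D_1}$ with exponent $\pm\langle\mu_1,\mu_2\rangle_\varrho$. Since $[\Delta]\neq0$, additivity of traces gives
\[
\tr\bigl(\Omega\mid(V_1\otimes V_2)_\kappa\bigr)=\pm\sum_{\mu_1+\mu_2=\kappa}\langle\mu_1,\mu_2\rangle_\varrho ,
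\]
with a sign that depends only on conventions.

Let $\Omega_0\in\hg\otimes\hg$ be the invariant symmetric tensor whose Cartan component is $\langle\cdot,\cdot\rangle_\varrho$. Its trace on $(V_1\otimes V_2)_\kappa$ is the same sum, because its root components have no diagonal entries. A tensor product of two minuscule representations is multiplicity free. So linear independence of characters gives $\Omega=\pm\Omega_0$. In standard coordinates both $\langle\cdot,\cdot\rangle_\varrho$ and the trace form of $V$ are positive multiples of the sum of squares. Hence $\Omega_0$ is a nonzero multiple of the tensor dual to the trace form, and it remains to rescale $c$.
\end{proof}

\subsection{An endomorphism of eigensheaves}

In the rest of this section $\phi$ is a bounded parameter and $\lambda=\phi^\sems$, so that $x=h/2$. Let $Z$ be the component containing $\lambda$, and put $\cR=\cR_\lambda$. The cocharacter $h$ gives a map $B\mathbb G_m\to\Par_G$ through which $\lambda$ factors. Thus
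\[
\cR=\bigoplus_{n\in\mathbb Z}\cR_n ,
\]
where $\cR_n$ is the direct image of the character of weight $n$.

Let $\Gamma$ be a discrete dense subgroup of a quotient of $W$ by a sufficiently small open subgroup of wild inertia, as in \cite[VIII.1]{FS}. It is an extension of $\mathbb Z[1/p]\rtimes\mathbb Z$ by a finite group, and it has the same cohomology as $W$ in the representations that we use. The stack $Z/\hat G$ is open and closed in the derived stack of $L$-homomorphisms from $\Gamma$; see \cite[VIII.1, VIII.2, X.1]{FS} and \cite[\S3]{Zhu}.

Let $\cF$ be a $\lambda$-eigensheaf. Then $c_\cF$ is a map $\cF\boxtimes V_\lambda\to\cF\boxtimes V_\lambda(1)[2]$, and $x$ is an endomorphism of the local system $V_\lambda$. Define
\[
\theta=\int\tr(x\,c_\cF)\in\End_\cD(\cF).
\]
For $\cE\in\QCoh(\Par_G)$, the group $H$ acts on $\cE_\lambda$, and hence so does $x$.

\begin{lm}\label{theta}
For $\cE=\cR_n$, one has $\cE*\theta=x\otimes1+1\otimes\theta$ on $\cE*\cF\cong\cE_\lambda\otimes\cF$.
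\end{lm}
\begin{proof}
Call $\cE$ \emph{good} if this identity holds. Direct sums and tensor products of good objects are good. Suppose that $\cE$ is good and that $\cE\to\cE'$ is surjective on the cohomology of the fibers at $\lambda$. Then $\cE*\cF\to\cE'*\cF$ is a split epimorphism, so $\cE'$ is good.

Evaluate Proposition~\ref{comm} on $\cF$, and apply $\int\tr_1((x\otimes1)\,\cdot\,)$ along the first leg. The Hecke operator at the second leg commutes with this operation, so $c'$ gives $T_V(\theta)$. Since $T_V\cF\cong\cF\boxtimes V_\lambda$, the map $c''$ gives $\theta\boxtimes1$. The map $\Delta_*\Omega$ gives $1\boxtimes\tr_1((x\otimes1)\Omega)=1\boxtimes x$. So the identity holds for $\cE=\cV$. It holds on $\Bun_G\times X$, and hence as an identity of $\Gamma$-equivariant maps. It follows that the homotopy coinvariants
\[
\cP=(\cV\otimes V_\lambda^\vee)_{h\Gamma}
\]
form a good object on $Z/\hat G$. Then $\Sym\cP$ is good as well. The evaluation $\cP_\lambda\to\Lambda$ is adjoint to a map $\cP\to\cR$. It suffices to show that the induced map $\Sym\cP\to\cR$ is surjective on the cohomology of the fibers at $\lambda$.

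The fiber of $\cR$ is the ring of functions on the derived automorphism group of $\lambda$. This group is the homotopy fixed point scheme $\hat G^{h\Gamma}$, where $\Gamma$ acts by conjugation through $\lambda$. The map on fibers is the restriction map
\[
\cO\bigl(\End(V)^{h\Gamma}\bigr)\longrightarrow\cO\bigl(\hat G^{h\Gamma}\bigr).
\]
Its cokernel on cohomology is supported on the closed subscheme $H$ of $\End(V)^\Gamma$. After translating by an element of $H$, it is enough to work on the $\Gamma$-stable open set $\det(1+g)\neq0$. There the Cayley transform $g\mapsto(1-g)(1+g)^{-1}$ identifies the pair $\hat G\subset\End(V)$ equivariantly with an open part of the linear pair $\hg\subset\End(V)$. For the linear pair the restriction map is split surjective, because $\hg$ is a $\Gamma$-equivariant direct summand of $\End(V)$.
\end{proof}

\subsection{Deforming the eigenvalue}

\begin{thm}\label{deform}
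Let $\phi$ be bounded and let $\lambda=\phi^\sems$. Let $A\in\cD$ be compact, ULA and $\lambda$-torsion. Suppose that
\begin{enumerate}
\item[(a)] all eigenvalues of $\Fr$ on $\Ext^*(A,T_{\End(V)}A)$ have nonnegative exponent;
\item[(b)] $\cR_\lambda*A\neq0$.
\end{enumerate}
Then $\cR_\phi*A\neq0$.
\end{thm}
\begin{proof}
The algebra $\End(A)$ is finite-dimensional. Passing to a summand that satisfies (b), we may assume that it is local. Put $\cF=\cR*A$, let $u:A\to\cF$ be the unit, and let $\theta\in\End(\cF)$ be as above.

\smallskip\noindent\emph{Step 1: there is $z\in\End(A)$ with $\theta g=gz$ for all $g\in\Ext^*(A,\cF)$.}
Put $U=\End(V)=V\otimes V^\vee$. For $B\in\cD$ lying over $Z$, the coevaluation followed by $c_{T_{V^\vee}B}$ defines a class
\[
\xi_B\in H^2\bigl(\Gamma,\RHom(B,\cU*B)(1)\bigr),
\]
natural in $B$. We have $\theta=\int\tr(x\,\xi_\cF)$.

Let a hat denote the tensor product with the completion of $\cO(Z)^{\hat G}$ at $\lambda$. It does not change the action on $\lambda$-torsion objects. By Hensel's lemma, $\hat\cV=\bigoplus_a\hat\cV_a$ according to the exponents of the eigenvalues of $\Fr$ modulo $\mathfrak m_\lambda$. Similarly $\hat\cU=\bigoplus_a\hat\cU_a$. In the universal Weil--Deligne pair $(r,N)$, the homomorphism $r$ preserves these gradings and $N$ raises them by one. So the filtration $\hat\cV_{\geq a}$ is $\Gamma$-stable. The subsheaf $\hat\cU_{\geq0}$ consists of the endomorphisms that preserve this filtration, and it carries the $\Gamma$-invariant functional
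\[
\tau:\hat\cU_{\geq0}\to\hat\cO,\qquad\tau(v)=\sum_aa\tr\bigl(v\mid\hat\cV_{\geq a}/\hat\cV_{>a}\bigr).
\]
On the fiber at $\lambda$ one has $\tau(v)=\tr(xv)$.

By (a), $\RHom(A,(\hat\cU/\hat\cU_{\geq0})*A)=0$. So $\xi_A$ lifts to $\hat\cU_{\geq0}*A$, and we may put $z=\int\tau(\xi_A)\in\End(A)$. For $g\in\Ext^*(A,\cF)$, naturality gives $\xi_\cF\,g=(\cU*g)\,\xi_A$. Applying $\int\tr(x\,\cdot\,)$ gives $\theta g=gz$.

\smallskip\noindent\emph{Step 2: $\RHom(A,\cR_n*A)=0$ for $n\neq0$.}
Choose $d\in\Lambda$ and $m\geq1$ with $(z-d)^m=0$. By Step 1, $(\theta-d)^m$ kills $\Ext^*(A,\cF)$, and in particular it kills $u$. Let $g\in\Ext^*(A,\cR_n*A)$, and put
\[
g'=(\cR_n*u)\,g\in\Ext^*(A,\cR_n*\cF)=H^*\bigl((\cR_n)_\lambda\bigr)\otimes\Ext^*(A,\cF).
\]
Then $\cR_n*(\theta-d)^m$ kills $g'$. By Lemma~\ref{theta},
\[
\bigl(x\otimes1+1\otimes(\theta-d)\bigr)^mg'=0 .
\]
The two summands commute. The first is semisimple and the second is nilpotent. Hence $(x\otimes1)g'=0$. The multiplication $\cR_n*\cF\to\cF$ takes $g'$ to $g$. It is induced by the counit $(\cR_n)_\lambda\to\Lambda$, which factors through the part of $h$-weight $n$. So $g=0$.

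\smallskip\noindent\emph{Step 3: conclusion.}
Let $\tilde\cR$ be the direct image of $\Lambda[t]$ under the map $\mathbb A^1\to\Par_G$ given by $t\mapsto(\lambda,tN_\phi)$. The cocharacter $h$ makes this map factor through $\mathbb A^1/\mathbb G_m$. So $\tilde\cR$ is graded, $t$ is homogeneous of nonzero degree, and the cone of $t$ is $\cR$ with the grading above. Consider the graded $\Lambda[t]$-module $E=\Hom(A,\tilde\cR*A)$ and its unit $\tilde u$, which has degree $0$. By (b), $\tilde u\neq0$. By Step 2, multiplication by $t$ is injective on a graded piece whenever its target has nonzero degree. Hence $t^j\tilde u\neq0$ for all $j$. Since $E$ is graded, it follows that $\tilde u\notin(t-1)E$. The cone of $t-1$ on $\tilde\cR$ is $\cR_\phi$. So the unit $A\to\cR_\phi*A$ is nonzero.
\end{proof}

\section{Proof of the compatibility without semisimplification}\label{s:proof}

\subsection{The upper bound}

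\begin{prop}\label{upper}
Let $\pi\in\Pi(G)$, $\phi=\rec_G(\pi)$ and $\phi'\in\Eig(\pi)$.
\begin{enumerate}
\item One has $r_{\rho,k}(\phi')\leq r_{\rho,k}(\phi)$ for all $\rho$ and $k$.
\item One has $(\nu_{\phi'},\nu_{\phi'})\geq(\nu_\phi,\nu_\phi)$, with equality only if $\phi'=\phi$ in $\Phi(G)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\cF$ be a $\phi'$-eigensheaf such that $\pi$ occurs in $i_1^*\cF$. By (C1), the results of \S\ref{s:HM} apply to $\cF$ and to every irreducible subquotient $\sigma$ of a Jacquet module of $\pi$.

(1) An irreducible summand of $\Std\circ\phi$ has a semisimplification of the form $\rho'\oplus\rho'(1)\oplus\cdots\oplus\rho'(m)$. We call this list a segment. Its bottom, top and center are its least, greatest and mean exponent. The number $r=r_{\rho,k}(\phi)$ is $\dim\rho$ times the number of segments that contain both $\rho$ and $\rho(k)$. Let $a$ be the exponent of $\rho$.

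Suppose that we are in Case O or U. Replacing $\rho$ by the conjugate dual of $\rho(k)$ changes neither side of the inequality. So we may assume that $2a+k\leq0$. By the Langlands classification, $\pi$ embeds into a representation $\delta_1\times\cdots\times\delta_s\rtimes\tau$ induced from the stabilizer of an isotropic flag. Here $\tau$ is tempered, and the $\delta_i$ are the essentially square-integrable representations attached to the segments with negative center, arranged by increasing center.

Let $S$ be the family of those $\delta_i$ whose top is less than $a+k$. Suppose $\delta\notin S$ precedes $\delta'\in S$. Then $\delta$ has a larger top than $\delta'$, and its center is no larger, so it has a smaller bottom. The two segments are not linked, and $\delta\times\delta'\cong\delta'\times\delta$ \cite[Theorem 9.7]{Zel80}. We may therefore move the members of $S$ to the front. Let $P$ be the stabilizer of the isotropic subspace that they occupy, and let $y$ be the determinant of that subspace over $K$. By Frobenius reciprocity, $r_P\pi$ has an irreducible subquotient $\sigma$ for which $y$ acts on $\Std\circ\iota\circ\rec^\FS(\sigma)$ as follows. It has weight $1$ on the sum of the segments in $S$, weight $-1$ on the sum of their conjugate duals, and weight $0$ on the rest.

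Write $V_\rho$ and $V_{\rho(k)}$ for the isotypic parts of this representation. No segment in $S$ contains $\rho(k)$, so the weights of $y$ on $V_{\rho(k)}$ are at most $0$. The dual of a segment in $S$ has bottom greater than $-a-k\geq a$, so it does not contain $\rho$. A segment that contains $\rho$ but not $\rho(k)$ has bottom at most $a$ and top less than $a+k$. It therefore has negative center and lies in $S$. So $y$ has weights $0$ and $1$ on $V_\rho$, and the weight $0$ has multiplicity $r$. Hence all weights of $y$ on
\[
\Hom\bigl(\textstyle\bigwedge^{r+1}V_\rho,\ \bigwedge^{r+1}V_{\rho(k)}\bigr)\subset\End\bigl(\textstyle\bigwedge^{r+1}\Std\bigr)
\]
are negative. Apply Lemma~\ref{HM} to the natural projector onto this subspace and to $f(N)=\bigwedge^{r+1}(N^k)$. We find that $N_{\phi'}^k$ has rank at most $r$ on $V_\rho$.

In Case GL the argument is the same, with all segments listed and with no duals.

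(2) Let $P$ and $\sigma$ be as in Theorem~\ref{known}(2). Take $\phi=\iota\circ\rec_M(\sigma)$, and put $\nu=\nu(\sigma)=\nu_\phi$. By Corollary~\ref{KN} with $y=-\nu$, we may conjugate $\phi'$ so that $\phi'^{\,\sems}=\phi^\sems$, $h_{\phi'}\in X_*(T_H)$ and $(h_{\phi'},\nu)\leq0$. Put $\nu'=\nu_{\phi'}=x-h_{\phi'}/2$. Then $(\nu',\nu)\geq(x,\nu)=(\nu,\nu)$, and so
\[
0\leq(\nu'-\nu,\nu'-\nu)\leq(\nu',\nu')-(\nu,\nu).
\]
If the right side is zero, then $\nu'=\nu$ and $h_{\phi'}=h_\phi$. By \S\ref{s:param} the parameters are then conjugate.
\end{proof}

\subsection{Discrete parameters}

\begin{prop}\label{disc}
Let $\pi\in\Pi(G)$ be essentially square-integrable, with parameter $\phi$. There is a weak $\phi$-eigensheaf $\cG$ such that $i_1^*\cG$ has finite length and $\pi$ occurs in it.
\end{prop}

We state the consequence first, because a special case of it enters the proof.

\begin{cor}\label{lower}
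Let $\sigma$ be an essentially square-integrable representation of a Levi subgroup $M$, and let $\pi$ be an irreducible subquotient of $I_P\sigma$. Then $\iota\circ\rec_M(\sigma)\in\Eig(\pi)$.
\end{cor}
\begin{proof}
Apply Proposition~\ref{disc} to the factors of $\sigma$, take the external product of the resulting sheaves, and apply Proposition~\ref{ind}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{disc}]
After a twist we may assume that $\phi$ is bounded. We replace $G$ by its quasisplit form, so that $\pi$ now lives on a basic stratum. In Case GL this is the trivial stratum. Put $\lambda=\phi^\sems$, and let $\Pi_\phi$ be the union of the packets of $\phi$ over the basic strata. Let $\cD^\circ\subset\cD$ be the localizing subcategory generated by the $\phi$-eigensheaves. It is stable under the spectral action.

\smallskip\noindent\emph{Step 1: localization.}
Since $\phi$ is bounded, $H^2(W,\hg_\phi)=0$. By the Euler characteristic formula, $H^1(W,\hg_\phi)$ has the same dimension as $S_\phi=Z_{\hat G}(\phi)$. This group is finite abelian in Cases O and U, and it is the central $\mathbb G_m$ in Case GL. So the unramified twists of $\phi$ by $S_\phi^\circ$ form a smooth open substack $j:\mathcal X\to\Par_G$. Its reduced fiber over $\lambda$ is $BS_\phi$, and in Cases O and U we have $\mathcal X=BS_\phi$.

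Write $\cR_\phi=\bigoplus_\eta\cR_{\phi,\eta}$, where $\eta$ runs over the characters of $S_\phi$. The summands are the direct images of perfect complexes on $\mathcal X$, and these generate the complexes supported on $BS_\phi$. Hence, for a $\lambda$-torsion object $B$, the object $B^\circ=j_*\cO*B$ lies in the localizing subcategory generated by $\cR_\phi*B$. In particular $B^\circ\in\cD^\circ$. Since $j_*\cO$ is an idempotent algebra that acts as the identity on $\cD^\circ$,
\begin{equation}\label{adj}
\RHom(B^\circ,\cF)=\RHom(B,\cF)\qquad\text{for all }\cF\in\cD^\circ .
\end{equation}
In Cases O and U these statements hold for every $B\in\cD$.

\smallskip\noindent\emph{Step 2: exponents.}
Let $\cF\in\cD^\circ$, let $P$ be a proper parabolic subgroup, and let $b\in B(M)$ be basic. We claim that if $\sigma$ occurs in $i_b^*\CT_P\cF$, then
\begin{equation}\label{pos}
(\nu(\sigma),y)>0\qquad\text{for all strictly dominant }y .
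\end{equation}
We may assume that $\cF$ is an eigensheaf. As $h=2x$ is central in $H$, Corollary~\ref{KN} and \eqref{central} give $(\nu(\sigma),y)\geq0$ for all dominant $y$.

Suppose equality holds for one strictly dominant $y$. Then $\nu(\sigma)=0$. By (C1) and transitivity, the weak inequality also holds for the constituents of the Jacquet modules of $\sigma$. Their exponents are orthogonal to $y$. A character that is dominant for a parabolic subgroup of $M$ becomes dominant for the corresponding parabolic subgroup of $G$ after adding a large multiple of $y$. So $\sigma$ is tempered by Casselman's criterion. By Theorem~\ref{known}, $\lambda$ is then the semisimplification of a bounded parameter that factors through $\LM$. That parameter is conjugate to $\phi$, which is discrete. This contradiction proves \eqref{pos}.

\smallskip\noindent\emph{Step 3: restriction to the semistable locus.}
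Let $\cF,\cF'\in\cD^\circ$, and let $b\in B(G)$ be non-basic. Apply (C2) and \eqref{pos} to $P$ and $\bar P$. We see that no central character occurs in both $i_b^*\cF$ and $i_b^!\cF'$. These complexes are therefore supported on disjoint finite subsets of the Bernstein variety, and $\RHom(i_b^*\cF,i_b^!\cF')=0$. By excision, restriction to the semistable locus is fully faithful on $\cD^\circ$.

By (C1), \eqref{pos} and Casselman's criterion, every representation that occurs in a basic stalk of $\cF$ is square-integrable. Its Fargues--Scholze parameter is $\lambda$, so it lies in $\Pi_\phi$.

Consider the locally finite complexes on the semistable locus in which only members of $\Pi_\phi$ occur. For $\pi'\in\Pi_\phi$ and such a complex $B$, the spectral sequence $\Ext^i(\pi',H^jB)\Rightarrow\Ext^{i+j}(\pi',B)$ has at most two columns, by \eqref{ext}. So the members of $\Pi_\phi$ are compact generators of this category. By \eqref{ext} again, the category is a product $\prod_{\pi'}\cD_{\pi'}$. The factor $\cD_{\pi'}$ is $D(\Lambda)$ in Cases O and U, and it is the category of torsion complexes over $\Lambda[[t]]$ in Case GL. In both cases it has no proper nonzero localizing subcategory. Hence restriction gives an equivalence
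\begin{equation}\label{equiv}
\cD^\circ\xrightarrow{\ \sim\ }\prod_{\pi'\in\Sigma}\cD_{\pi'}
\end{equation}
for some subset $\Sigma\subset\Pi_\phi$. For $\pi'\in\Sigma$, let $\cF_{\pi'}\in\cD^\circ$ be the object that restricts to $\pi'$.

\smallskip\noindent\emph{Step 4: the proposition holds if $\pi\in\Sigma$.}
Put $\cG=\cR_\phi*\cF_\pi$. It is nonzero by Step 1. So the unit $\cF_\pi\to\cG$ is nonzero, and $\pi$ occurs in $\cG$ by \eqref{equiv}. Perfect complexes on $\mathcal X$ preserve the compact objects of $\cD^\circ$. So each $\cR_{\phi,\eta}*\cF_\pi$ has basic stalks of finite length. Only finitely many $\eta$ contribute to a given stratum. This is clear in Cases O and U, and in Case GL different $\eta$ move $\cF_\pi$ to different components of $\Bun_G$.

If $N_\phi=0$, then $BS_\phi$ is the whole reduced fiber of $\Par_G$ over $\lambda$, since it is open in that fiber and every point specializes to it. Then $i_{b!}\pi'\in\cD^\circ$ for every $\pi'\in\Pi_\phi$, and $\Sigma=\Pi_\phi$. So Proposition~\ref{disc} and Corollary~\ref{lower} are now proved for parameters that are trivial on $\SL_2$.

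\smallskip\noindent\emph{Step 5: $\Sigma$ contains a representation on the trivial stratum.}
The centralizer of $h$ in $\LG$ is a Levi subgroup that contains $\lambda(W)$. After conjugation it is $\LM$, and $y=h$ is a strictly dominant element of $X^*(M)$ for some parabolic subgroup $P$. Write $\lambda=\iota\circ\lambda_M$. The parameter $\lambda_M$ comes from a discrete parameter, trivial on $\SL_2$, of a Levi subgroup $M_0\subset M$. Let $\sigma_0\in\Pi(M_0)$ have that parameter. Let $\sigma\in\Pi(M)$ be a subrepresentation of a representation induced from $\sigma_0$, and let $\pi_0\subset I_P\sigma$ be irreducible.

By the known case of Corollary~\ref{lower}, $\pi_0$ occurs in $i_1^*\cF$ for some $\lambda$-eigensheaf $\cF$. Hence $\sigma$ occurs in $r_Pi_1^*\cF$. Put $A=i_{1!}I_{\bar P}Q_\sigma$. By Bernstein's second adjunction and (C1),
\[
\RHom(A,B)=\RHom(i_{1!}Q_\sigma,\CT_PB)\qquad\text{for all }B\in\cD .
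\]
So $\RHom(A,\cF)\neq0$, which gives hypothesis (b) of Theorem~\ref{deform}.

Now let $U=\End(V)$. By Proposition~\ref{fil}, $\RHom(A,T_UA)$ has an $\Fr$-equivariant filtration with graded pieces $\RHom(i_{1!}Q_\sigma,\cU_k*\CT_PA)$. By (C3) these vanish for $k<0$. On the $k$-th piece, $\Fr$ satisfies its characteristic polynomial on $\cU_k$. The coefficients of that polynomial act on $Q_\sigma$ by their values at $\lambda_M$, up to nilpotents. Since $y=2x$, the eigenvalues of $\Fr$ on this piece have exponent $k/2\geq0$. This is hypothesis (a).

By Theorem~\ref{deform}, the unit $A\to\cR_\phi*A$ is nonzero. So the $\phi$-eigensheaf $\cR_\phi*A$ has a nonzero stalk at the trivial bundle. In Case GL the packet on that stratum is $\{\pi\}$, and the proof is complete.

\smallskip\noindent\emph{Step 6: $\Sigma=\Pi_\phi$ in Cases O and U.}
Suppose not. The group $S_\phi$ acts faithfully on $V$, so its characters on $V$ generate its character group. By \eqref{HKW} and Step 5, there are $\pi_1\in\Pi_\phi\setminus\Sigma$ and $\pi_2\in\Sigma$, on strata $b_1$ and $b_2$, such that $B=T_Vi_{b_1!}\pi_1$ satisfies
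\[
\chi\bigl(\RHom(i_{b_2}^*B,\pi_2)\bigr)\neq0 .
\]
On the other hand $T_{V^\vee}\cF_{\pi_2}$ lies in $\cD^\circ$, so by \eqref{equiv}
\[
\RHom(B,\cF_{\pi_2})=\RHom(\pi_1,i_{b_1}^*T_{V^\vee}\cF_{\pi_2})=0 .
\]
By \eqref{adj}, the functor $C\mapsto C^\circ$ sends compact objects of $\cD$ to compact objects of $\cD^\circ$. So $\RHom(C,\cF_{\pi_2})$ is finite-dimensional for every compact $C$. Thus each $i_b^!\cF_{\pi_2}$ is admissible. Being supported at finitely many points of the Bernstein variety, it has finite length. The object $B$ is compact and ULA, so excision gives a finite sum
\[
0=\chi\bigl(\RHom(B,\cF_{\pi_2})\bigr)=\sum_{b\in B(G)}\chi\bigl(\RHom(i_b^*B,i_b^!\cF_{\pi_2})\bigr).
\]
The terms with $b$ non-basic vanish, because $G_b$ then has noncompact center. The basic terms add up to $\chi(\RHom(i_{b_2}^*B,\pi_2))\neq0$. This is a contradiction.
\end{proof}

\subsection{End of the proof}

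\begin{proof}[Proof of Theorem~\ref{A}]
Part (1) follows from Theorem~\ref{known}(2) and Corollary~\ref{lower}. For part (2), put $\phi=\rec_G(\pi)$ and let $\phi'\in\Eig(\pi)$. The two parameters have the same semisimplification by Theorem~\ref{known}(3). By Proposition~\ref{upper}(1), either $\phi'\prec\phi$ or all their ranks agree. In the second case $\Std\circ\phi'\cong\Std\circ\phi$. Then $(\nu_{\phi'},\nu_{\phi'})=(\nu_\phi,\nu_\phi)$, and $\phi'=\phi$ by Proposition~\ref{upper}(2).
\end{proof}

\section{Applications}\label{s:app}

The proof just given also establishes Theorem~\ref{A} in Case GL.

\begin{proof}[Proof of Corollary~\ref{B}]
(1) We may assume that $G$ is quasisplit. Then $\phi=\iota\circ\phi_M$ for a discrete parameter $\phi_M$ of a Levi subgroup. The claim follows from Theorem~\ref{known}(1) and Corollary~\ref{lower}.

(2) One inclusion is Theorem~\ref{A}(1). Conversely, suppose that $\phi\in\Eig(\pi)$ is bounded. Then $\nu_\phi=0$, so equality holds in Proposition~\ref{upper}(2), and $\phi=\rec_G(\pi)$.

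(3) Let $\phi\prec\rec_G(\pi)$. Write $\phi=\iota\circ\rec_M(\sigma)$ with $\sigma$ essentially square-integrable. The rank inequalities mean that the segments of $\rec_G(\pi)$ are obtained from those of $\phi$ by repeatedly replacing two linked segments with their union and intersection \cite{Zel81}. By \cite[Theorem 7.1]{Zel80} and the Zelevinsky involution, $\pi$ is then a subquotient of $I_P\sigma$. So $\phi\in\Eig(\pi)$ by Corollary~\ref{lower}. The rest is Theorem~\ref{A}.
\end{proof}

\end{document}
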